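\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent\textit{Proof: }}{~\hfill\rule{2mm}{3mm}\vspace{.2in}}

\def\Bbb{\mathbb{B}}
\def\Cbb{\mathbb{C}}
\def\Pbb{\mathbb{P}}
\def\Qbb{\mathbb{Q}}
\def\Dcal{\mathcal{D}}
\def\Ecal{\mathcal{E}}
\def\Tcal{\mathcal{T}}
\def\wh{\widehat}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Galois Conjugates of Chambers and Residual Finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The boundary of a chamber of a real line arrangement runs along a cycle of complex curves, and this cycle lifts to every finite cover. Galois conjugation preserves the lifting property but destroys the chamber. We use this observation to prove that, for $n\geq 2$, every standard arithmetic lattice in $\PU(n,1)$ and every lattice in $\Sp(n,1)$ has a convex cocompact subgroup that is not separable. From the braid arrangement we obtain a torsion-free, hyperbolic, CAT(0) group that is not residually finite. It is an amalgam of two copies of a cocompact lattice in $\PU(2,1)$.
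\end{abstract}

\section{Introduction}

An orientation of a complete graph comes from a linear order as soon as its restriction to every triangle does. In geometric terms, a chamber of the braid arrangement can be recognized from the subarrangements of rank 2. McConville proved the same for all simplicial and supersolvable arrangements \cite{mcconville}. Yoshinaga later showed that a failure of this local-to-global principle is visible in the topology of the complexified arrangement, where it produces a nontrivial higher homotopy group \cite{yoshinaga}; see also \cite{ddp}.

We study an analogous principle in which the tests are finite covers. Consider the six lines $z_i=z_j$, $1\leq i<j\leq 4$, in the projective plane. After blowing up the four triple points, the chamber $z_1<z_2<z_3<z_4$ becomes a pentagon whose sides lie on a cycle of five complex curves. Since the pentagon is contractible, this cycle lifts to a closed cycle of curves in every cover branched along the arrangement. One may ask whether a cycle of curves that lifts to all finite covers must lift to the universal cover. The first condition is algebraic, so it is preserved by Galois conjugation. We show that the second is not, and that in negative curvature this has strong consequences for the fundamental group.

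A subgroup $\Lambda$ of a group $\Gamma$ is \emph{separable} if it is an intersection of subgroups of finite index. The group $\Gamma$ is \emph{residually finite} if its trivial subgroup is separable. Let $\Gamma$ be a lattice in $\PU(n,1)$, acting on the unit ball $\Bbb^n\subseteq\Cbb^n$. A \emph{complex geodesic} is a nonempty intersection of $\Bbb^n$ with an affine complex line. We call it \emph{periodic} if its stabilizer in $\Gamma$ acts on it cocompactly. A \emph{polygon} for $\Gamma$ is a cyclic sequence
$$x_1,D_1,x_2,D_2,\ldots,x_m,D_m$$
where each $D_i$ is a periodic complex geodesic, $x_i$ and $x_{i+1}$ are distinct points of $D_i$, and $D_i\neq D_{i+1}$.

\begin{theorem}\label{thm_main_polygon}
If a lattice $\Gamma$ in $\PU(n,1)$ has a polygon with $m$ sides, then $\Gamma$ has a convex cocompact subgroup that is not separable. This subgroup is a free product of $m$ closed surface groups.
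\end{theorem}

The most familiar lattices are the \emph{standard} arithmetic ones, which are defined by quadratic or Hermitian forms as recalled in Section \ref{sec_arithmetic}. Bergeron, Haglund, and Wise proved that in a standard cocompact lattice of $\SO(n,1)$ every convex cocompact subgroup is separable \cite{bhw}. Sun found finitely generated subgroups of such lattices that are not separable \cite{sun}, but these are necessarily not convex cocompact. Over the complex numbers and the quaternions we obtain the opposite of the real answer.

\begin{theorem}\label{thm_main_arithmetic}
Let $n\geq 2$. If $\Gamma$ is a standard arithmetic lattice in $\PU(n,1)$, or any lattice in $\Sp(n,1)$, then $\Gamma$ has a convex cocompact subgroup that is not separable.
\end{theorem}

The lattices in Theorem \ref{thm_main_arithmetic} need not be cocompact, so the Picard modular groups are included. Our method says nothing about lattices without periodic complex geodesics.

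A cocompact lattice in $\PU(n,1)$ is a hyperbolic group, and its convex cocompact subgroups are its quasiconvex subgroups. A question going back to Gromov \cite{gromov} asks whether all hyperbolic groups are residually finite. Agol, Groves, and Manning proved that a positive answer would make every quasiconvex subgroup of a hyperbolic group separable \cite{agm}. Theorem \ref{thm_main_arithmetic} therefore implies a negative answer. The pentagon above gives a direct construction, without appeal to \cite{agm}.

\begin{theorem}\label{thm_main_double}
There exist a torsion-free cocompact lattice $\Gamma'$ in $\PU(2,1)$ and a subgroup $\Lambda$, isomorphic to a free product of five closed surface groups, such that the double $\Gamma'*_{\Lambda}\Gamma'$
\begin{enumerate}
\item is torsion-free and hyperbolic,
\item is the fundamental group of a compact, nonpositively curved space, and
\item is not residually finite.
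\end{enumerate}
\end{theorem}

Gromov's question has been pursued intensively, and we make no claim of priority for the bare existence of a counterexample. The contribution of these theorems is that the failure already occurs in classical lattices of rank one. We do not know whether it can occur for the fundamental group of a closed Riemannian manifold of negative curvature, that is, whether such a group can fail to be residually finite.

The ingredients of the proof are classical. Galois conjugates of the boundary of the pentagon give the five-term relation in the Grothendieck--Teichm\"uller group of Drinfeld and Ihara \cite{drinfeld,ihara}. The fact that a path has infinitely many conjugates is Grothendieck's argument for the injectivity part of his section conjecture \cite{grothendieck}. Our subgroup is assembled from long broken geodesics, as in the combination theorem of Gitik \cite{gitik}, and the passage from a subgroup to a double is the trick used by Long and Niblo \cite{long.niblo}. What we add is that a conjugate polygon may be chosen with all of its sides long. It then closes up in every finite quotient, while negative curvature prevents it from closing up in the ball.

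Section \ref{sec_paths} reviews the Galois action on paths. In Section \ref{sec_polygons} we conjugate polygons and prove Theorem \ref{thm_main_polygon}. Theorem \ref{thm_main_arithmetic} is proved in Section \ref{sec_arithmetic}, and Theorem \ref{thm_main_double} in Section \ref{sec_braid}.

\section{Paths}\label{sec_paths}

An element $g$ of a group $\Gamma$ lies in the \emph{profinite closure} of a subset $S$ if $\psi(g)\in\psi(S)$ for every homomorphism $\psi$ from $\Gamma$ to a finite group. A subgroup is separable exactly when it equals its profinite closure. By restricting homomorphisms, we see that a subgroup that is not separable in $\Gamma$ is not separable in any group containing $\Gamma$. We write $\wh{\Gamma}$ for the profinite completion of $\Gamma$.

Let $V$ be a smooth, connected, quasi-projective complex variety. For $p,q\in V$, let $\pi(V;p,q)$ be the set of homotopy classes of paths from $p$ to $q$. The group $\pi_1(V,p)$ acts freely and transitively on this set. Let $\wh{\pi}(V;p,q)$ be the inverse limit of the quotients of $\pi(V;p,q)$ by the normal subgroups of finite index in $\pi_1(V,p)$. Concatenation of paths, images under morphisms, and path lifting in finite covers all extend continuously to these completions.

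For a subfield $k\subseteq\Cbb$, let $\overline{k}$ be its algebraic closure in $\Cbb$, and let $G_k=\Gal(\overline{k}/k)$. If $V,p,q$ are defined over $k$, then $\wh{\pi}(V;p,q)$ is the set of \'etale paths from $p$ to $q$ in $V_{\overline{k}}$. This follows from the Riemann existence theorem and the invariance of the \'etale fundamental group under extension of algebraically closed fields of characteristic zero. We use the following consequence.

\begin{theorem}[see \cite{sga1}, Expos\'es V, XII, XIII]\label{thm_action}
If $V,p,q$ are defined over $k$, then $G_k$ acts continuously on $\wh{\pi}(V;p,q)$. These actions have the following properties.
\begin{enumerate}
\item They commute with concatenation, and they fix the constant paths.
\item They commute with morphisms defined over $k$.
\item If $W\to V$ is a finite \'etale cover defined over $k$, with fibers $W_p$ and $W_q$, then the path lifting map $W_p\times\wh{\pi}(V;p,q)\to W_q$ is equivariant.
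\end{enumerate}
\end{theorem}

The Mordell--Weil theorem, as extended by N\'eron, states that $A(k)$ is a finitely generated group if $A$ is an abelian variety over a finitely generated field $k$ \cite[Chapter 6]{lang}.

\begin{lemma}[see \cite{grothendieck}]\label{lem_infinite_orbit}
Let $\phi:V\to A$ be a morphism to an abelian variety with $\phi(p)\neq\phi(q)$. Assume $V,A,\phi,p,q$ are defined over a finitely generated field $k$. Then every $G_k$-orbit in $\wh{\pi}(V;p,q)$ is infinite.
\end{lemma}

\begin{proof}
After a translation, we may assume $\phi(p)=0$. Put $a=\phi(q)\neq 0$. Suppose $\gamma\in\wh{\pi}(V;p,q)$ has a finite orbit. Its stabilizer is closed and of finite index, so it equals $G_{k'}$ for a finite extension $k'$ of $k$.

For $N\geq 1$, multiplication by $N$ is a finite \'etale cover $A\to A$ defined over $k$. Lift $\phi(\gamma)$ to this cover starting at $0$, and let $b$ be the endpoint. Then $Nb=a$. By Theorem \ref{thm_action}, the point $b$ is fixed by $G_{k'}$, so $b\in A(k')$. Hence $a$ is divisible by every positive integer in the finitely generated abelian group $A(k')$. This forces $a=0$, a contradiction.
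\end{proof}

\begin{lemma}\label{lem_escape}
Suppose $G_k$ acts continuously on Hausdorff spaces $P_1,\ldots,P_m$. For each $i$, let $\gamma_i\in P_i$ have infinite orbit, and let $F_i\subseteq P_i$ be finite. Then there exists $\sigma\in G_k$ with $\sigma\gamma_i\notin F_i$ for all $i$.
\end{lemma}

\begin{proof}
The stabilizer of $\gamma_i$ is a closed subgroup of infinite index in the compact group $G_k$, so it has Haar measure zero. The elements to be avoided form finitely many cosets of these stabilizers.
\end{proof}

\section{Polygons}\label{sec_polygons}

We give $\Bbb^n$ its invariant metric with sectional curvature in $[-4,-1]$. Complex geodesics are convex, and two distinct points lie on exactly one of them. A discrete group of isometries is \emph{convex cocompact} if it has a quasiconvex orbit. Equivalently, it acts cocompactly on a nonempty closed convex set \cite{bowditch}.

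An \emph{$(R,\theta)$-path} is a finite or bi-infinite concatenation of geodesic segments of length at least $R$, where the two segments issuing from each break point form an angle of at least $\theta$. By comparison with the hyperbolic plane, two consecutive segments form a quasigeodesic with constants depending only on $\theta$. The local-to-global principle for quasigeodesics and the Morse lemma then give the following standard fact.

\begin{lemma}[see \cite{cdp}, Chapter 3]\label{lem_broken}
For every $\theta>0$ there exist $R_0,r>0$ with the following property. Every $(R_0,\theta)$-path is a quasigeodesic with distinct endpoints, possibly at infinity, and it lies within Hausdorff distance $r$ of the geodesic joining them.
\end{lemma}

Fix a lattice $\Gamma$ in $\PU(n,1)$ and a polygon $x_1,D_1,\ldots,x_m,D_m$, and put $x_{m+1}=x_1$. Until the proof of Theorem \ref{thm_main_polygon}, we assume that
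\begin{equation}\label{eq_standing}
\Gamma\ \mbox{is torsion-free, and}\ x_{i+1}\notin\Gamma x_i\ \mbox{for all}\ i.
\end{equation}
The quotient $X=\Gamma\backslash\Bbb^n$ is a smooth quasi-projective variety. This is due to Kodaira when $X$ is compact, to Baily and Borel when $\Gamma$ is arithmetic \cite{baily.borel}, and to Mok in general \cite{mok}.

Let $H_i$ be the stabilizer of $D_i$ in $\Gamma$. Then $C_i=H_i\backslash D_i$ is a smooth projective curve of genus at least 2. The natural map $f_i:C_i\to X$ is holomorphic, hence algebraic. We say the polygon is \emph{visible} if, for each $i$, some morphism from $X$ to an abelian variety takes distinct values at the images of $x_i$ and $x_{i+1}$. This condition is only needed in Section \ref{sec_braid}.

\begin{proposition}\label{prop_conjugate}
For every $R>0$ there exist elements $a_i\in H_i$ and normal subgroups $N_i$ of finite index in $H_i$ such that
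\begin{enumerate}
\item\label{prop_conjugate_long} $d(x_i,hx_{i+1})\geq R$ for all $h\in N_ia_i$,
\item\label{prop_conjugate_deep} every nontrivial element of $N_i$ moves both $x_i$ and $x_{i+1}$ by at least $R$, and
\item\label{prop_conjugate_closed} the identity lies in the profinite closure of $N_1a_1N_2a_2\cdots N_ma_m$ in $\Gamma$.
\end{enumerate}
If the polygon is visible, we may take $N_i=H_i\cap\Gamma'$ for a single normal subgroup $\Gamma'$ of finite index in $\Gamma$.
\end{proposition}

\begin{proof}
For $x\in\Bbb^n$, write $\overline{x}$ for its image in $X$. Given $x,y\in\Bbb^n$, we identify $\Gamma$ with $\pi(X;\overline{x},\overline{y})$ by sending $h$ to the image of a path from $x$ to $hy$. Under these identifications, concatenation is multiplication in $\Gamma$. Let $p_i,q_i\in C_i$ be the images of $x_i,x_{i+1}$, and identify $H_i$ with $\pi(C_i;p_i,q_i)$ in the same way. Passing to completions, we have
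$$\wh{\pi}(C_i;p_i,q_i)=\wh{H}_i,\qquad\wh{\pi}(X;\overline{x}_i,\overline{x}_{i+1})=\wh{\Gamma},$$
and $f_i$ induces the natural homomorphism $\wh{H}_i\to\wh{\Gamma}$, which we also call $f_i$.

Let $\gamma_i\in\pi(C_i;p_i,q_i)$ be the image of the segment $[x_i,x_{i+1}]$. The loop $f_1(\gamma_1)\cdots f_m(\gamma_m)$ is trivial, since it lifts to a loop in $\Bbb^n$.

By (\ref{eq_standing}) we have $p_i\neq q_i$, so the embedding of $C_i$ in its Jacobian takes distinct values at $p_i$ and $q_i$. Choose a finitely generated field $k$ over which $X$, all $C_i,f_i,p_i,q_i$, and these embeddings are defined. By Lemma \ref{lem_infinite_orbit}, each $\gamma_i$ has infinite $G_k$-orbit. Since $\Gamma$ is discrete, the sets
\begin{align*}
F_i&=\{h\in H_i:\ d(x_i,hx_{i+1})<R\},\\
F_i'&=\{h\in H_i-\{1\}:\ d(x_i,hx_i)<R\ \mbox{or}\ d(x_{i+1},hx_{i+1})<R\}
\end{align*}
are finite. By Lemma \ref{lem_escape}, there exists $\sigma\in G_k$ such that $\eta_i=\sigma\gamma_i\in\wh{H}_i$ lies outside $F_i$ for every $i$. Applying $\sigma$ to the trivial loop above, Theorem \ref{thm_action} gives
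\begin{equation}\label{eq_relation}
f_1(\eta_1)f_2(\eta_2)\cdots f_m(\eta_m)=1\quad\mbox{in}\ \wh{\Gamma}.
\end{equation}

The surface group $H_i$ is residually finite. We may therefore choose a normal subgroup $N_i$ of finite index that is disjoint from $F_i'$, and such that $\eta_i$ is not congruent modulo $N_i$ to any element of $F_i$. Choose $a_i\in H_i$ congruent to $\eta_i$ modulo $N_i$. Then (\ref{prop_conjugate_long}) and (\ref{prop_conjugate_deep}) hold.

Let $\psi$ be a homomorphism from $\Gamma$ to a finite group. Choose $h_i\in H_i$ congruent to $\eta_i$ modulo $N_i\cap\ker\psi$. Then $h_i\in N_ia_i$, and equation (\ref{eq_relation}) shows that $\psi(h_1\cdots h_m)=1$. This proves (\ref{prop_conjugate_closed}).

Now assume the polygon is visible, and choose $k$ so that the morphisms witnessing this are also defined over $k$. By Lemma \ref{lem_infinite_orbit}, each path $f_i(\gamma_i)$ has infinite orbit in $\wh{\pi}(X;\overline{x}_i,\overline{x}_{i+1})$. Hence we may choose $\sigma$ so that $f_i(\eta_i)\in\wh{\Gamma}$ lies outside $F_i$ for every $i$. The group $\Gamma$ is finitely generated and linear, so it is residually finite. Choose a normal subgroup $\Gamma'$ of finite index that is disjoint from every $F_i'$, and such that no $f_i(\eta_i)$ is congruent modulo $\Gamma'$ to an element of $F_i$. Then $N_i=H_i\cap\Gamma'$ has the two properties required above.
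\end{proof}

Distinct complex geodesics through a point have tangent spaces that meet only in $0$. Hence there exists $\theta>0$ such that, for every $i$, any segment of $D_{i-1}$ and any segment of $D_i$ issuing from $x_i$ form an angle of at least $\theta$. Let $R_0$ and $r$ be the constants of Lemma \ref{lem_broken}. They depend only on the polygon.

Let $R\geq R_0$, and let $a_i,N_i$ be given by Proposition \ref{prop_conjugate}. Put $b_1=1$ and $b_{i+1}=a_1\cdots a_i$. Define
$$y_i=b_ix_i\quad(1\leq i\leq m+1),\qquad E_i=b_iD_i,\quad M_i=b_iN_ib_i^{-1}\quad(1\leq i\leq m).$$
The complex geodesic $E_i$ contains $y_i$ and $y_{i+1}$, and $M_i$ acts on it cocompactly. Finally, let
$$\Lambda=\langle M_1,\ldots,M_m\rangle,\qquad g=b_{m+1}.$$
The chain $E_1,\ldots,E_m$ runs from $y_1$ to $y_{m+1}=gy_1$.

\begin{proposition}\label{prop_subgroup}
The group $\Lambda$ is convex cocompact and is the free product of $M_1,\ldots,M_m$. The element $g$ lies in the profinite closure of $\Lambda$ in $\Gamma$, but not in $\Lambda$.
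\end{proposition}

\begin{proof}
We have $N_1a_1\cdots N_ma_m=M_1\cdots M_mg\subseteq\Lambda g$. By Proposition \ref{prop_conjugate}(\ref{prop_conjugate_closed}), the element $g^{-1}$ lies in the profinite closure of $\Lambda$, and therefore so does $g$.

Let $\Lambda^*$ be the abstract free product $M_1*\cdots*M_m$. It is the fundamental group of the graph of groups on the path with vertices
$$y_1,E_1,y_2,\ldots,y_m,E_m,y_{m+1},$$
where $E_i$ carries the group $M_i$ and all other vertex and edge groups are trivial. Let $\Tcal$ be its Bass--Serre tree. This tree has \emph{point vertices} $(\lambda,i)$ and \emph{disc vertices} $\lambda M_i$ for $\lambda\in\Lambda^*$. The vertex $(\lambda,i)$ is adjacent to $\lambda M_{i-1}$ if $i>1$, to $\lambda M_i$ if $i\leq m$, and to nothing else. We assign the point $\lambda y_i$ to $(\lambda,i)$, and the complex geodesic $\lambda E_i$ to $\lambda M_i$.

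A path without backtracking between point vertices of $\Tcal$ determines a broken geodesic in $\Bbb^n$, obtained by joining the points assigned to consecutive point vertices. We claim that this is an $(R,\theta)$-path.

Two consecutive point vertices are distinct neighbors of some disc vertex $\lambda M_i$. After translating by $(\lambda b_i)^{-1}$, the neighbors of this vertex are assigned the points $hx_i$ and $ha_ix_{i+1}$ for $h\in N_i$. Two points of different kinds are at distance at least $R$ by Proposition \ref{prop_conjugate}(\ref{prop_conjugate_long}). Two points of the same kind, with different $h$, are at distance at least $R$ by Proposition \ref{prop_conjugate}(\ref{prop_conjugate_deep}) and the normality of $N_i$. Next, at an intermediate point vertex $(\lambda,i)$, one segment lies in $\lambda E_{i-1}$ and the other in $\lambda E_i$. Since $a_{i-1}$ preserves $D_{i-1}$, the isometry $\lambda b_i$ carries $(D_{i-1},x_i,D_i)$ to $(\lambda E_{i-1},\lambda y_i,\lambda E_i)$. Hence the angle is at least $\theta$, proving the claim.

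By Lemma \ref{lem_broken}, distinct point vertices are assigned distinct points. In particular $\lambda y_1\neq y_1$ for $\lambda\neq 1$, so $\Lambda^*\to\Lambda$ is an isomorphism. Moreover $\lambda y_1\neq y_{m+1}=gy_1$ for all $\lambda$, so $g\notin\Lambda$.

Let $\Ecal$ be the set of complex geodesics $\lambda E_i$. By Lemma \ref{lem_broken}, a geodesic between two points of $\Lambda y_1$ lies within distance $r$ of $\bigcup\Ecal$. Since each $M_i$ acts cocompactly on $E_i$, this union lies within a bounded distance of $\Lambda y_1$. Hence the orbit $\Lambda y_1$ is quasiconvex.
\end{proof}

We now prove Theorem \ref{thm_main_polygon}.

\medskip

\begin{proof}
Let $\Gamma$ be any lattice with a polygon. Being finitely generated and linear, it is virtually torsion-free and residually finite. The elements carrying some $x_i$ to $x_{i+1}$ form a finite set that does not contain the identity. Hence a subgroup of finite index satisfies (\ref{eq_standing}), and it has the same polygon. Proposition \ref{prop_subgroup} provides a group $\Lambda$ of the required form that is not separable in this subgroup. Therefore $\Lambda$ is not separable in $\Gamma$.
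\end{proof}

Negative curvature is essential in Proposition \ref{prop_subgroup}. A rectangle in a product of two curves also has conjugates with long sides, but there a broken geodesic with four long sides and right angles can close up.

\section{Arithmetic Lattices}\label{sec_arithmetic}

Let $F$ be a totally real number field, and let $K$ be a totally imaginary quadratic extension of $F$. Consider a Hermitian form on $K^{n+1}$ that has signature $(n,1)$ at one real place of $F$ and is definite at the others. The matrices over the integers of $K$ that preserve this form project to a lattice in $\PU(n,1)$. A lattice is \emph{standard arithmetic} if, up to conjugacy, it is commensurable with one of these.

Using the distinguished place, we view $\Bbb^n$ as the set of negative lines in $\Cbb^{n+1}$. A plane $W\subseteq K^{n+1}$ containing a negative vector has signature $(1,1)$, and it determines a complex geodesic. Suppose $W$ is \emph{anisotropic}, meaning that it has no nonzero vector of length zero. Then the arithmetic subgroups of $\SU(W)$ are cocompact \cite{borel.hc}, so this complex geodesic is periodic.

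\begin{proposition}\label{prop_triangle}
If $n\geq 2$, every standard arithmetic lattice in $\PU(n,1)$ has a polygon with three sides.
\end{proposition}

\begin{proof}
It suffices to find three linearly independent negative vectors in $K^{n+1}$, any two of which span an anisotropic plane. Being independent and negative is a nonempty open condition on triples in $\Cbb^{n+1}$, and $K$ is dense in $\Cbb$. If $F\neq\Qbb$, then the form is definite at some place, so every plane is anisotropic and we are done.

Assume $F=\Qbb$, and let $p$ be a prime that is inert in $K$. Nondegenerate Hermitian spaces over the completion $K_p$ are classified by their dimension and their determinant modulo norms. Since $n+1\geq 3$, the space $K_p^{n+1}$ contains an anisotropic plane. Choose three pairwise independent vectors in this plane. A pair of vectors spans an anisotropic plane exactly when the negative of its Gram determinant is neither zero nor a norm, which is an open condition. By weak approximation, some triple in $K^{n+1}$ satisfies both this condition at $p$ and the open condition at the real place.
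\end{proof}

We now prove Theorem \ref{thm_main_arithmetic}.

\medskip

\begin{proof}
The complex case follows from Proposition \ref{prop_triangle} and Theorem \ref{thm_main_polygon}.

Let $\Gamma$ be a lattice in $\Sp(n,1)$ with $n\geq 2$. It is arithmetic by the theorems of Corlette and Gromov--Schoen \cite{corlette,gromov.schoen}. By the classification of such lattices (see \cite{emery.kim}), up to conjugacy $\Gamma$ is commensurable with the integral unitary group of a Hermitian form over a totally definite quaternion algebra $Q$. The center $F$ of $Q$ is totally real, and the form has signature $(n,1)$ at one place and is definite at the others.

Diagonalize the form, so that its coefficients lie in $F$. A maximal subfield $K$ of $Q$ is a totally imaginary quadratic extension of $F$. The same diagonal form on $K^{n+1}$ defines a subgroup $\SU(n,1)\subseteq\Sp(n,1)$, which preserves a totally geodesic copy of $\Bbb^n$ in quaternionic hyperbolic space. A torsion-free subgroup of finite index in $\Gamma\cap\SU(n,1)$ acts faithfully on this copy as a standard arithmetic lattice. By the complex case, it has a convex cocompact subgroup that is not separable. This subgroup remains convex cocompact in $\Sp(n,1)$, and it is not separable in $\Gamma$.
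\end{proof}

\section{The Braid Arrangement}\label{sec_braid}

Let $\Pbb^2$ be the projectivization of $\Cbb^4/\Cbb(1,1,1,1)$. Let $Z$ be its blowup at the four points $z_i=z_j=z_l$. We write $e_{ijl}$ for the exceptional curves and $\ell_{ij}$ for the strict transforms of the lines $z_i=z_j$. These ten smooth curves have normal crossings. Let $X$ be the normalization of $Z$ in the extension of its function field generated by fifth roots of all ratios of the forms $z_i-z_j$.

\begin{theorem}[Hirzebruch \cite{hirzebruch}]\label{thm_hirzebruch}
The surface $X$ is smooth, and $X\to Z$ is a finite Galois cover, unbranched outside the ten curves. Over these curves it has the local form $(s,t)\mapsto(s^5,t)$, or $(s,t)\mapsto(s^5,t^5)$ at a crossing. Moreover, $X=\Gamma\backslash\Bbb^2$ for a torsion-free cocompact lattice $\Gamma$ in $\PU(2,1)$.
\end{theorem}

A \emph{mirror} is a connected component of the preimage in $\Bbb^2$ of one of the ten curves. By the local form of the cover, a mirror is a smooth complex curve fixed pointwise by a nontrivial automorphism of $\Bbb^2$, so it is a complex geodesic. It covers a compact curve in $X$, so it is periodic. The set $\Dcal$ of all mirrors is locally finite and $\Gamma$-invariant.

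The next proposition uses the rank 2 subarrangements to distinguish the vertices of a chamber.

\begin{proposition}\label{prop_pentagon}
The lattice $\Gamma$ has a visible polygon $x_1,D_1,\ldots,x_5,D_5$ satisfying (\ref{eq_standing}), where $D_1,\ldots,D_5$ are mirrors in distinct $\Gamma$-orbits.
\end{proposition}

\begin{proof}
The closure in $Z$ of the real chamber $z_1<z_2<z_3<z_4$ is a pentagon. Its sides lie, in cyclic order, on the five distinct curves
$$\ell_{12},\quad e_{123},\quad\ell_{23},\quad e_{234},\quad\ell_{34}.$$
The open chamber is simply connected and misses the branch locus, so it lifts to $\Bbb^2$. Each boundary point has arbitrarily small neighborhoods that meet the chamber in a connected set. By the local form of the cover, the lift therefore extends continuously to the closed pentagon. Each side lifts into a mirror. These mirrors and the lifted vertices form a polygon. The mirrors have distinct images in $Z$, as do the vertices, so they lie in distinct $\Gamma$-orbits.

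For a triple $i<j<l$, the formula $(z_i-z_j:z_j-z_l)$ defines a morphism $\rho_{ijl}:Z\to\Pbb^1$, since its base point has been blown up. Taking fifth roots lifts $\rho_{ijl}$ to a rational map from $X$ to the Fermat curve $a^5+b^5=c^5$. This curve has positive genus and $X$ is smooth, so the rational map is a morphism. The Fermat curve embeds in its Jacobian. It thus suffices to separate the ends of each side by some $\rho_{ijl}$. In the following table, each value of $\rho_{ijl}$ is named by the equation that defines it.
$$
\begin{array}{c|c|c|c}
\mbox{side}&\mbox{map}&\mbox{first end}&\mbox{second end}\\\hline
\ell_{12}&\rho_{134}&z_3=z_4&z_1=z_3\\
e_{123}&\rho_{123}&z_1=z_2&z_2=z_3\\
\ell_{23}&\rho_{124}&z_1=z_2&z_2=z_4\\
e_{234}&\rho_{234}&z_2=z_3&z_3=z_4\\
\ell_{34}&\rho_{124}&z_2=z_4&z_1=z_2
\end{array}
$$
The two values in each row are distinct, so the polygon is visible.
\end{proof}

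Since $\Gamma$ is torsion-free and cocompact, each nontrivial element of $\Gamma$ translates along a unique geodesic, its \emph{axis}. The axis lies in every nonempty closed convex set preserved by the element.

\begin{lemma}\label{lem_overlap}
For every $r>0$ there exists $s>0$ such that the $r$-neighborhoods of any two distinct mirrors intersect in a set of diameter at most $s$.
\end{lemma}

\begin{proof}
Since $\Gamma$ is cocompact and $\Dcal$ is locally finite, there are finitely many orbits of pairs of mirrors at distance at most $2r$. It therefore suffices to prove that the intersection is bounded for one pair $D\neq D'$.

Suppose it contains an unbounded sequence $(u_j)$. Choose $h_j$ in the stabilizer of $D$ so that the points $h_ju_j$ remain in a compact set. The elements $h_j$ take infinitely many values, while the mirrors $h_jD'$ take finitely many by local finiteness. Hence some nontrivial element $h_j^{-1}h_l$ preserves both $D$ and $D'$. Its axis lies in $D\cap D'$, which contains at most one point. This is a contradiction.
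\end{proof}

A subgroup $\Lambda$ of $\Gamma'$ is \emph{malnormal} if $\Lambda\cap c\Lambda c^{-1}=\{1\}$ for all $c\in\Gamma'-\Lambda$.

\begin{proposition}\label{prop_malnormal}
Some subgroup $\Gamma'$ of finite index in $\Gamma$ contains a malnormal, convex cocompact subgroup $\Lambda$ that is not separable in $\Gamma'$. The group $\Lambda$ is a free product of five closed surface groups.
\end{proposition}

\begin{proof}
Take the polygon of Proposition \ref{prop_pentagon}, with its constants $\theta,R_0,r$ from Section \ref{sec_polygons}. Let $s$ be given by Lemma \ref{lem_overlap}, and choose $R>\max(R_0,2r+2s)$. Since the polygon is visible, we may apply Proposition \ref{prop_conjugate} with $N_i=H_i\cap\Gamma'$, where $\Gamma'$ is normal and of finite index in $\Gamma$. Define $E_i,M_i,\Lambda,g,\Tcal$, and $\Ecal$ as in Section \ref{sec_polygons}.

By normality, $M_i$ is the full stabilizer of $E_i$ in $\Gamma'$. In particular $\Lambda\subseteq\Gamma'$. Subgroups of finite index in $\Gamma'$ have finite index in $\Gamma$, so Proposition \ref{prop_subgroup} shows that $\Lambda$ is not separable in $\Gamma'$. Only malnormality remains to be proved.

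Let $w$ be a nontrivial element of $\Lambda$ with axis $A$. We claim that $A$ is a union of segments of length at least $R-2r$, each lying within distance $r$ of a member of $\Ecal$. If $w$ fixes a vertex of $\Tcal$, then this is a disc vertex, and $A$ lies in a member of $\Ecal$. Otherwise $w$ translates along a line in $\Tcal$. This line determines a bi-infinite $w$-invariant $(R,\theta)$-path, each of whose segments lies in a member of $\Ecal$. By Lemma \ref{lem_broken}, the path lies within distance $r$ of the geodesic joining its ends. That geodesic is $w$-invariant, so it is $A$. Project the break points to $A$. The segments between consecutive projections cover $A$ and have length at least $R-2r$. By convexity of the distance function, each lies within distance $r$ of a member of $\Ecal$. This proves the claim.

Now let $c\in\Gamma'$, and suppose $w$ is a nontrivial element of $\Lambda\cap c\Lambda c^{-1}$. The claim covers the axis of $w$ in two ways, once using $\Ecal$ and once using $c\Ecal$. Take a segment from the first cover, and a segment from the second that contains its midpoint. They overlap in length at least $(R-2r)/2>s$. By Lemma \ref{lem_overlap}, the corresponding mirrors coincide. Thus
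$$\lambda E_i=c\lambda'E_j$$
for some $\lambda,\lambda'\in\Lambda$ and some $i,j$. The mirrors $E_1,\ldots,E_5$ lie in distinct $\Gamma$-orbits, so $i=j$. Then $\lambda^{-1}c\lambda'$ is an element of $\Gamma'$ stabilizing $E_i$, so it lies in $M_i$. Hence $c\in\Lambda$.
\end{proof}

We finish with the proof of Theorem \ref{thm_main_double}.

\medskip

\begin{proof}
Let $\Gamma'$ and $\Lambda$ be given by Proposition \ref{prop_malnormal}, and let $G=\Gamma'*_{\Lambda}\Gamma'$.

(1) An amalgam of torsion-free groups is torsion-free. An amalgam of two hyperbolic groups along a subgroup that is quasiconvex and malnormal in both is hyperbolic \cite{bestvina.feighn,kharlampovich.myasnikov}. Both statements apply to $G$.

(2) Let $\Omega\subseteq\Bbb^2$ be a nonempty closed convex set on which $\Lambda$ acts cocompactly. The map $\Lambda\backslash\Omega\to\Gamma'\backslash\Bbb^2$ is a local isometry of compact, nonpositively curved spaces. Use it to attach the ends of $(\Lambda\backslash\Omega)\times[0,1]$ to two copies of $\Gamma'\backslash\Bbb^2$. The result is compact and has fundamental group $G$. Attaching a tube along local isometries preserves nonpositive curvature \cite[Proposition II.11.13]{bridson.haefliger}.

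(3) Choose $g\in\Gamma'-\Lambda$ in the profinite closure of $\Lambda$ in $\Gamma'$, and let $g_1,g_2$ be its copies in the two factors of $G$. By the normal form theorem for amalgams, $g_1\neq g_2$. Let $\psi$ be a homomorphism from $G$ to a finite group, and let $\psi_1,\psi_2$ be its restrictions to the factors. The pair $(\psi_1,\psi_2)$ is a homomorphism from $\Gamma'$ to a finite group, so it takes the same value at $g$ as at some $\lambda\in\Lambda$. Since $\psi_1$ and $\psi_2$ agree on $\Lambda$, we obtain
$$\psi(g_1)=\psi_1(\lambda)=\psi_2(\lambda)=\psi(g_2).$$
Hence $g_1g_2^{-1}$ is a nontrivial element of $G$ that is trivial in every finite quotient.
\end{proof}

\end{document}
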